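\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,latexsym}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Dfi}{Definition}[section]
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\vec{\Phi}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\len}{length}
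\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1.}\ }
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}
\title{The Regularity of Target Harmonic Maps beyond Conformality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract : }{\it We prove that a target harmonic map from a Riemann surface into a closed sub-manifold of $\R^m$, of class $W^{1,q}$ and with distortion in $L^p$, is smooth and harmonic when $1/p+2/q\le 1$. For every other pair of exponents we give a counterexample. We also prove that a two-dimensional parametrized stationary varifold with real multiplicity bounded from below is a branched minimal immersion with constant multiplicity.}

\medskip

\noindent{\bf Math. Class. 58E20, 49Q05, 49Q20, 30C65, 53C23}

\section{Introduction}

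The viscosity method of Rivi\`ere \cite{Ri1} produces min-max minimal surfaces in a closed sub-manifold $N^n\subset\R^m$ in a weak form: a weakly conformal $W^{1,2}$ map from a Riemann surface, carrying an integer multiplicity. A priori such a map is critical only for the variations obtained by applying a deformation of the target to a piece of the surface. In \cite{Ri2} Rivi\`ere introduced the name {\it target harmonic} for this property. He proved that weakly conformal target harmonic maps are smooth and harmonic, and left open whether conformality is needed. Pigati and Rivi\`ere \cite{PR} extended the theorem to bounded integer multiplicities. Both proofs rest on the monotonicity formula and on Allard's theorem, which are lost when the map is not conformal.

In the present work we answer the question of \cite{Ri2}, we find the exact range of exponents in which target harmonic maps are harmonic, and we remove the integrality of the multiplicity. Throughout, $\Sigma$ is a connected Riemann surface, $N^n\subset\R^m$ is a smooth closed sub-manifold, and $\F\in W^{1,2}_{loc}(\Sigma,N^n)$. The second fundamental form $A$ of $N^n$ is signed so that the harmonic map equation reads $-\Delta\F=A(\F)(\nabla\F,\nabla\F)$ in conformal coordinates. We need three definitions. The first two follow \cite{Ri2,PR}.

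\begin{Dfi}
A property holds for {\bf almost every domain} if, for each non-negative $\rho\in C^\infty_c(\Sigma)$, it holds for $\Om=\{\rho>t\}$ for almost every regular value $t>0$. \hfill$\Box$
\end{Dfi}

\begin{Dfi}
Let $\theta:\Sigma\to[1,\infty)$ be measurable, with $\theta|\nabla\F|^2\in L^1_{loc}$, and consider the conformally invariant expression
\[
\cL(v):=\int_\Sigma\theta\,\big[\nabla\F\cdot\nabla v-v\cdot A(\F)(\nabla\F,\nabla\F)\big]\,dx .
\]
The map $\F$ is {\bf target harmonic with weight $\theta$} if $\cL({\bf 1}_\Om F(\F))=0$ for almost every domain $\Om$ and every smooth $F:\R^m\to\R^m$ vanishing near the compact set $\F(\p\Om)$. When $\theta\equiv1$ it is called {\bf target harmonic}. \hfill$\Box$
\end{Dfi}

\begin{Dfi}
Let $s_1\ge s_2\ge0$ be the singular values of $\nabla\F$. The {\bf distortion} of $\F$ is $K:=s_1/s_2$, with $K=1$ if $s_1=0$ and $K=\infty$ if $s_1>s_2=0$. The area element is $J:=s_1s_2$. \hfill$\Box$
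\end{Dfi}

Weak conformality means $K\equiv 1$. Our main result is the following.

\begin{Th}\label{th-1}
A target harmonic map satisfying
\be\label{hyp}
K\,(1+|\nabla\F|^2)\in L^1_{loc}
\ee
is smooth and harmonic. This applies in particular if $\F\in W^{1,q}_{loc}$ and $K\in L^p_{loc}$ with
\[
\frac1p+\frac2q\le1 .\eqno\Box
\]
\end{Th}

This range is optimal.

\begin{Th}\label{th-2}
Let $0<p<\infty$ and $2\le q\le\infty$ satisfy $1/p+2/q>1$. There is a target harmonic map between closed surfaces which belongs to $W^{1,q}$, has distortion in $L^p$, and is not harmonic. If $q<\infty$ it can be taken to be a homeomorphism of the flat torus. \hfill$\Box$
\end{Th}

So target harmonic maps need not be harmonic. For $W^{1,2}$ maps, bounded distortion is enough and no condition $K\in L^p$ with $p<\infty$ is. For Lipschitz maps the threshold is $K\in L^1$.

Our last result extends the theorem of \cite{PR}, where $\theta$ is bounded and integer valued. The lower bound on $\theta$ is kept, as in Allard's theory.

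\begin{Th}\label{th-3}
Let $\F$ be non-constant, weakly conformal, and target harmonic with a real weight $\theta\ge1$. Then $\theta$ is almost everywhere constant and $\F$ is a smooth branched minimal immersion. \hfill$\Box$
\end{Th}

Projecting $\R^m$ onto a flat torus, one deduces that a weakly conformal solution $\F:D^2\to\R^m$ of $\dv(\theta\nabla\F)=0$, with $\theta$ bounded above and below by positive constants, is harmonic. This is proved in \cite{PR} when $\theta$ is integer valued or $m=2$.

In the proof of theorem~\ref{th-1}, a curvature bound takes the place of the monotonicity formula. We show that $\F$ is locally a length-minimizing disc. By the theorem of Petrunin and Stadler \cite{PS}, in the form given by Lytchak and Wagner \cite{LW}, the induced length metric then has curvature bounded above. This gives quadratic area growth, which allows us to approximate any test function by functions of $\F$. Area growth plays a similar role in Rajala's uniformization theorem \cite{Ra}. For planar homeomorphisms, target harmonicity is the inner variational equation of the mean distortion of $\F^{-1}$; Martin and Yao \cite{MY} have regularity results for equations of that type. The proof of theorem~\ref{th-3} borrows from \cite{PR} the idea of blowing up at a point touched by a disc of regular points. Theorem~\ref{th-2} uses convex integration \cite{MS}, with laminates inspired by the staircase laminates of \cite{Fa,AFS}.

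\section{Continuity and admissible test functions.}

In this section and the next, $\F$ is target harmonic with weight $\theta$ and satisfies (\ref{hyp}). We work in a conformal chart. Almost everywhere,
\be\label{KJ}
|\nabla\F|^2\le 2KJ\qquad\mbox{and}\qquad K^2J\le K|\nabla\F|^2 .
\ee
Fix $r_0>0$ such that $|A(\F)(\nabla\F,\nabla\F)|\le|\nabla\F|^2/(2r_0)$. By weak compactness in $L^2(\theta\,dx)$, for functions supported in a fixed compact set,
\be\label{conv}
v_k\to v\mbox{ uniformly and }|\nabla v_k|\le C|\nabla\F|\quad\Longrightarrow\quad\cL(v_k)\to\cL(v).
\ee

\begin{Lm}\label{lm-cont}
The map $\F$ is continuous and differentiable almost everywhere. Let $U$ be open and relatively compact in the chart.
\begin{itemize}
\item[(a)] $\cL({\bf 1}_UF(\F))=0$ for every Lipschitz $F$ vanishing near $\F(\p U)$.
\item[(b)] If $\diam\F(\ov U)\le r_0$ and $y_0\in\F(\ov U)$, the maximum of $|\F-y_0|$ on $\ov U$ is attained on $\p U$. \hfill$\Box$
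\end{itemize}
\end{Lm}

\pf{lemma~\ref{lm-cont}}
By the Courant--Lebesgue lemma, every point is the center of arbitrarily small discs $\Om$ on which the target harmonic identity holds and for which $\F(\p\Om)$ lies in a ball $B_\delta(y_0)$, with $y_0\in N^n$ and $\delta\le r_0/2$ arbitrarily small. Set
\[
\rho:=|\F-y_0|,\qquad E(t):=\int_{\Om\cap\{\rho>t\}}\theta|\nabla\F|^2 .
\]
Take $F(y)=\psi(|y-y_0|)(y-y_0)$, with $\psi$ non-decreasing and zero on $[0,\delta]$. This gives
\be\label{maxp}
\int_\Om\theta\,\psi(\rho)\Big(1-\frac{\rho}{2r_0}\Big)|\nabla\F|^2\le0 .
\ee
Letting $\psi\uparrow{\bf 1}_{(\delta,\infty)}$ we obtain $E(\delta)\le C\,E(r_0)$.

Now let $0\le\chi\le 1$ be smooth on $\R^m$, zero on $B_{r_0/2}(y_0)$ and equal to $1$ outside $B_{r_0}(y_0)$. For $i<j$ put $f=(\Phi^i,\Phi^j)$, and let $T$ be the push-forward by $f$ of ${\bf 1}_\Om\,\chi(\F)\,\theta\,\nabla f\nabla f^t\,dx$. It is a compactly supported measure on $\R^2$ with values in non-negative symmetric matrices. Testing with $F(y)=\chi(y)\sum_{l=i,j}\zeta^l(y^i,y^j)e_l$ shows that $\dv T$ has mass at most $C\,E(\delta)$.

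Serre's inequality \cite[Theorem 2.3]{Se} states that $\int\det S\le C(\int|\dv S|)^2$ for smooth, compactly supported, non-negative symmetric fields $S$ on $\R^2$. By mollification and Fatou's lemma, the absolutely continuous part of $T$ satisfies $\int\det T^{ac}\le C\,E(\delta)^2$. By the area formula, $T^{ac}(y)$ dominates the sum of the matrices $\theta\,\nabla f\nabla f^t/|\det\nabla f|$ over the points of $f^{-1}(y)\cap\Om$ where $\rho>r_0$ and $f$ has an invertible approximate differential. Each of these matrices has determinant $\theta^2$, and the determinant is superadditive on non-negative matrices. Summing over $i<j$,
\[
\int_{\Om\cap\{\rho>r_0\}}\theta^2J\le C\,E(\delta)^2 .
\]
With (\ref{KJ}) and the Cauchy--Schwarz inequality we conclude that
\[
E(\delta)\le C\,E(r_0)\le C\Big(\int_\Om K|\nabla\F|^2\Big)^{1/2}E(\delta).
\]
For small $\Om$ this forces $E(\delta)=0$, so $(\rho-\delta)^+\in W^{1,2}_0(\Om)$ vanishes. Hence $\F$ is continuous.

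For smooth $F$, (a) follows by using the level sets of a function in $C_c^\infty(U)$ equal to $1$ on $U\cap\F^{-1}(\mathrm{supp}\,F)$. The Lipschitz case follows from (\ref{conv}). Inequality (\ref{maxp}) on $U$ gives (b). Finally, (b) and the Courant--Lebesgue lemma give, for small $r$,
\be\label{osc}
\big(\diam\F(B_r(x))\big)^2\le C\int_{B_{2r}(x)}|\nabla\F|^2 .
\ee
So $\F$ is differentiable almost everywhere by Stepanov's theorem.
\fin

For the rest of this section $\Om$ is a convex open set, relatively compact in the chart, with $\diam\F(\ov\Om)\le r_0$. For $x,x'\in\ov\Om$ put
\[
d_\Om(x,x'):=\inf\big\{\len(\F\circ c)\ ;\ c\mbox{ is a continuous path in }\ov\Om\mbox{ from }x\mbox{ to }x'\big\}.
\]

\begin{Lm}\label{lm-lsc}
Let $c_k$ be paths in $\ov\Om$ whose end points converge to $x$ and $x'$. Let $\gamma_k$ be curves in $\R^m$ with $\sup|\F\circ c_k-\gamma_k|\to0$ and $\limsup\len(\gamma_k)\le D$. Then $d_\Om(x,x')\le D$. \hfill$\Box$
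\end{Lm}

\pf{lemma~\ref{lm-lsc}}
For a compact convex $Q\subset\ov\Om$, let $e_Q(x,x')$ be the infimum of the numbers $D$ for which such sequences exist with $c_k$ in $Q$. It is at least $|\F(x)-\F(x')|$, and at most $\len(\F\circ c)$ for any path $c$ in $Q$ from $x$ to $x'$.

Assume $e_Q(x,x')<\infty$ and let $\delta>0$. We claim that there are points $x=x_0,\dots,x_l=x'$ and compact convex sets $Q_i\subset Q$ of diameter at most $\delta$, containing $x_{i-1}$ and $x_i$, with
\be\label{refine}
\sum_i e_{Q_i}(x_{i-1},x_i)\le e_Q(x,x')+\delta .
\ee
Take $c_k,\gamma_k$ in $Q$ with $D<e_Q(x,x')+\delta/2$. Along a subsequence the images of $c_k$ converge in the Hausdorff distance to a compact set $Z$, and $\F(Z)$ lies in a rectifiable curve. By the area formula $J=0$ a.e.\ on $Z$. Since $K<\infty$ a.e., also $\nabla\F=0$ a.e.\ on $Z$.

We can therefore choose a rectangular grid $\Gamma$, with cells of diameter at most $\delta$, along which $\F$ is absolutely continuous with derivative zero a.e.\ on $\Gamma\cap Z$. Cover $\Gamma\cap Z$ by finitely many disjoint, connected, relatively open subsets $I_1,\dots,I_h$ of $\Gamma\cap Q$ on which the total variation of $\F$ is less than $\delta/2$. For large $k$, the path $c_k$ meets $\Gamma$ only in these sets.

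Follow $c_k$ until it hits some $I_j$, jump to its last visit to $I_j$, and continue in the same way. We retain at most $h+1$ non-overlapping subarcs of $c_k$, each in one closed cell, separated by jumps inside distinct sets $I_j$. Along a subsequence the cells and the indices $j$ are fixed and the end points converge. Take for the $Q_i$ the intersections of $Q$ with closed cells. The retained subarcs contribute at most $D$ to (\ref{refine}). The jumps, realized by simple arcs in $\ov{I_j}$ cut at the vertices of the grid, contribute at most $\delta/2$. This proves the claim.

Apply the claim to $\ov\Om$, then to each link of the resulting chain, and so on, with $\delta$'s tending to zero and of total sum less than $\ep$. Since the sets $Q_i$ are nested and their diameters tend to zero, the chains converge to a continuous path $c$ from $x$ to $x'$. It satisfies $\len(\F\circ c)\le e_{\ov\Om}(x,x')+\ep$.
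\fin

We call a continuous function $v$ on $\ov\Om$ {\it admissible} if $|v(x)-v(x')|\le\lambda\,d_\Om(x,x')$ for some constant $\lambda$. Restricting to lines, we see that $v\in W^{1,2}$ and $|\nabla v|\le\lambda|\nabla\F|$. Admissible functions form an algebra which contains the components of $\F$. If $v$ is admissible and vanishes on the boundary of an open set $V\subset\Om$, then ${\bf 1}_Vv$ is admissible.

For $r>0$, call {\it $r$-cell} a connected component of $\ov\Om\cap\F^{-1}(W)$, where $W\subset\R^m$ is an open ball of radius $r$. These sets are relatively open and path connected. Let $d_r(x,x')$ be the infimum of $\sum|\F(x_i)-\F(x_{i-1})|$ over the finite chains from $x$ to $x'$ in which consecutive points share an $r$-cell. Then $d_r$ is a continuous pseudometric and $d_r\le d_\Om$. A chain yields a path $c$ and a polygon $\gamma$ with $|\F\circ c-\gamma|\le2r$. Hence, by lemma~\ref{lm-lsc},
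\be\label{dr}
\liminf_k d_{r_k}(x_k,x_k')\ge d_\Om(x,x')\qquad\mbox{if }r_k\to0,\ x_k\to x,\ x'_k\to x'.
\ee

\begin{Lm}\label{lm-test}
If $v:\ov\Om\to\R^m$ is admissible and vanishes on $\p\Om$, then $\cL(v)=0$. \hfill$\Box$
\end{Lm}

\pf{lemma~\ref{lm-test}}
We may assume $v=\varphi\,e$, with $e\in\R^m$ and $\varphi$ admissible with constant $\lambda$. By (\ref{dr}) and compactness,
\[
\varphi_r(x):=\min_{x'}\big[\varphi(x')+\lambda\,d_r(x,x')\big]
\]
converges uniformly to $\varphi$ as $r\to0$. On each $r$-cell we have $|\varphi_r(x)-\varphi_r(x')|\le\lambda|\F(x)-\F(x')|$, so $\varphi_r$ is there a $\lambda$-Lipschitz function of $\F$. On the $r$-cells which meet $\p\Om$ we have $|\varphi_r|\le\ep_r:=\|\varphi_r-\varphi\|_\infty+2\lambda r$. Replace $\varphi_r$ by $\mathrm{sign}(\varphi_r)(|\varphi_r|-\ep_r)^+$, which vanishes on those cells.

Use a partition of unity on $N^n$ subordinate to balls of radius $r$. It writes $\varphi_re$ as a finite sum of functions ${\bf 1}_UF(\F)$, where $U$ is an $r$-cell disjoint from $\p\Om$ and $F$ is Lipschitz and vanishes near $\F(\p U)$. Thus $\cL(\varphi_re)=0$, and we conclude by (\ref{conv}).
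\fin

\begin{Lm}\label{lm-dist}
For every $x\in\Om$ we have $d_\Om(x,\p\Om)^2\le C\int_\Om\theta|\nabla\F|^2$. \hfill$\Box$
\end{Lm}

\pf{lemma~\ref{lm-dist}}
Let $u:=d_r(\cdot,\p\Om)$, which is admissible with constant $1$, and let $E(t):=\int_{\{u>t\}}\theta|\nabla\F|^2$. Fix $t\ge0$, $h>0$ and a component $V$ of $\{u>t+h\}$. We first show that
\be\label{diamV}
\diam\F(V)\le4E(t)/h .
\ee
Let $u_\ep$ and $\F_\ep$ be mollifications of $\min((u-t)^+,h)$, extended by zero, and of $\F$. We have $\limsup\int|\nabla u_\ep||\nabla\F_\ep|\le E(t)$. By the coarea formula, $u_\ep$ has a regular value in $(h/4,3h/4)$ on whose level set $\int|\nabla\F_\ep|\le2E(t)/h+o(1)$. For small $\ep$ this level set lies in $\Om$, and one of its Jordan curves encloses $V$. Lemma~\ref{lm-cont}(b) gives (\ref{diamV}).

Take $y_0\in\F(V)$ and $\eta:=\min((u-t-h)^+/h,1)$. Lemma~\ref{lm-test} with $v={\bf 1}_V\,\eta\,(\F-y_0)$ gives
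\[
\frac12\int_V\theta\,\eta\,|\nabla\F|^2\le\frac{\diam\F(V)}{h}\int_V\theta|\nabla\F|^2 .
\]
Summing over $V$, we get $E(t+2h)\le8E(t)^2/h^2$. Let $H^2=32E(0)$ and apply this successively with $h=2^{-j}H$, $j\ge0$. After $j$ steps the energy is at most $4^{-j}E(0)$. So $E(4H)=0$, that is $u\le4H$. We let $r\to0$ and use (\ref{dr}).
\fin

\section{The harmonicity of target harmonic maps.}

\subsection{The curvature bound.}

We use the following result.

\begin{Th}[{\cite[Theorem 1.1]{LW}}]\label{th-LW}
Let $f$ be a continuous map from the closed disc into a CAT$(\kappa)$ space $Y$. Assume that the pseudodistance $\inf_c\len(f\circ c)$ is finite and continuous. Assume also that $f$ is length-minimizing: if $g$ maps the disc into $Y$, agrees with $f$ on the boundary, and satisfies $\len(g\circ c)\le\len(f\circ c)$ for all curves $c$, then equality holds for all $c$. Then the metric space obtained by identifying points at pseudodistance zero is CAT$(\kappa)$. \hfill$\Box$
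\end{Th}

Let $\kappa>0$ bound the sectional curvatures of $N^n$. Around any given point we choose a small disc $B$ such that $\F$ is absolutely continuous on $\p B$, and such that $\len\F(\p B)$, $\diam\F(\ov B)$ and $\int_B\theta|\nabla\F|^2$ are small. Then $\F(\ov B)$ lies in a closed convex geodesic ball $Y\subset N^n$, which is CAT$(\kappa)$. Write $d:=d_B$, and let $\pi:\ov B\to X$ be the projection onto the associated metric space. The map $\F$ factors as $\hat\Phi\circ\pi$, with $\hat\Phi:X\to\R^m$ $1$-Lipschitz.

\begin{Lm}\label{lm-cat}
If $B$ is small enough, then $d$ is continuous and $X$ is a compact CAT$(\kappa)$ space of diameter at most $\min(1/10,\kappa^{-1/2})$. \hfill$\Box$
\end{Lm}

\pf{lemma~\ref{lm-cat}}
For a convex open $\Om\subset B$, lemma~\ref{lm-dist} bounds the $d$-diameter of $\ov\Om$ by $\len\F(\p\Om)+C(\int_\Om\theta|\nabla\F|^2)^{1/2}$. Taking $\Om=B$ bounds the diameter of $X$. Taking $\Om=B\cap B_s(x)$, with $x\in\ov B$ and $s\to0$ given by the Courant--Lebesgue lemma, shows that $d$ is continuous.

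Let $g$ be a competitor for $f=\F|_{\ov B}$ as in theorem~\ref{th-LW}. Then $g$ is admissible with constant $1$, so $|\nabla g|\le|\nabla\F|$. Put $v:=g-\F$. Both maps take values in $N^n$, so the component of $v$ normal to $N^n$ at $\F$ is $O(|v|^2)$. Since $\cL(v)=0$,
\[
0\ge\int_B\theta\big(|\nabla g|^2-|\nabla\F|^2\big)\ge\int_B\theta|\nabla v|^2-C\int_B\theta|v|^2|\nabla\F|^2 .
\]
Let $\delta:=\diam\F(\ov B)$ and $y_0\in\F(\ov B)$. The identity $\cL(|v|^2(\F-y_0))=0$ and the Cauchy--Schwarz inequality give
\[
\int_B\theta|v|^2|\nabla\F|^2\le16\,\delta^2\int_B\theta|\nabla v|^2 .
\]
For small $\delta$ it follows that $v=0$. Hence theorem~\ref{th-LW} applies.
\fin

\subsection{The area estimate.}

Let $G\subset B$ be the set where $\F$ is differentiable with a differential of rank two. Outside $G$ we have $\nabla\F=0$ almost everywhere.

Fix $z\in X$ and a disc $B'\subset B$ on whose boundary $\F$ is absolutely continuous. Let $\gamma:[0,\ell]\to X$ be the arclength parametrization of $\pi|_{\p B'}$, and put $\delta(s):=d(z,\gamma(s))$. For $t\in[0,1]$ let $c(s,t)$ be the point at distance $t\,\delta(s)$ from $z$ on the geodesic from $z$ to $\gamma(s)$. By comparison with the sphere,
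\be\label{cone}
d(c(s,t),c(s',t))\le2t\,|s-s'|,\qquad d(c(s,t),c(s,t'))=\delta(s)\,|t-t'| .
\ee

\begin{Lm}\label{lm-area}
The image of $c$ contains $\pi(G\cap B')$. For every Borel function $\phi\ge0$,
\be\label{area}
\int_{B'}\phi\big(d(z,\pi(x))\big)\,J\,dx\le2\int_0^\ell\frac{1}{\delta(s)}\int_0^{\delta(s)}\phi(\tau)\,\tau\,d\tau\,ds .
\ee
\hfill$\Box$
\end{Lm}

\pf{lemma~\ref{lm-area}}
Let $x\in G\cap B'$. Choose a linear map $L:\R^m\to\R^2$ and a closed disc $D\subset B'$ centered at $x$ on which $w:=L(\F-\F(x))$ satisfies $|w(x')-(x'-x)|\le|x'-x|/2$. Take $0<\ep<\min_{\p D}|w|$, and view $S^2$ as $\R^2$ with $\{|y|\ge\ep\}$ collapsed to a base point. Define $\omega:\ov B\to S^2$ as $w$ on $D$ and as the base point elsewhere.

A path which starts in $D\cap\{|w|<\ep\}$ and leaves $D$ must cross $\p D$. So $\omega$ is constant on the fibers of $\pi$, and $\omega=\hat\omega\circ\pi$ with $\hat\omega$ continuous. Since $\omega^{-1}(0)=\{x\}$, we get $\hat\omega^{-1}(0)=\{\pi(x)\}$, and $\pi$ is injective on $G\cap B'$.

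The map $\omega$ has degree $\pm1$ on $(\ov{B'},\p B')$. As $X$ is contractible, $\pi|_{\ov{B'}}$ is homotopic relative to the boundary to the cone from $z$ over $\pi|_{\p B'}$. Therefore $\hat\omega\circ c$ takes the value $0$, and $\pi(x)$ is in the image of $c$.

By (\ref{cone}), the Lipschitz map $\hat\Phi\circ c$ has Jacobian at most $2t\,\delta(s)$. Distinct preimages in $G\cap B'$ of a point $y$ under $\F$ give distinct preimages of $y$ under $\hat\Phi\circ c$. The area formula, applied to both maps, bounds the left side of (\ref{area}) by $\iint\phi(t\delta(s))\,2t\,\delta(s)\,dt\,ds$. This is the right side.
\fin

Recall that a map is {\it light} if it is constant on no non-trivial continuum. The next proof adapts the $\log\log$ argument of Manfredi and Villamor \cite{MV}.

\begin{Lm}\label{lm-light}
Assume that $\F$ is not constant on $B$. Then $d(x,x')>0$ for all $x\in B$ and $x'\in\ov B\setminus\{x\}$, and $\F$ is light on $B$. \hfill$\Box$
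\end{Lm}

\pf{lemma~\ref{lm-light}}
Rescale $B$ to the unit disc. Fix $x\in B$ and put $\delta:=d(x,\cdot)$. For $0<\ep<1/10$ let $\phi(\tau):=[(\tau+\ep)\log(\tau+\ep)]^{-2}$. Then
\[
\frac1\delta\int_0^\delta\phi(\tau)\,\tau\,d\tau\le\frac1{\delta+\ep}\int_0^\delta\phi(\tau)(\tau+\ep)\,d\tau\le\phi(\delta)^{1/2}.
\]
So (\ref{area}) gives $\int_{B_s}\phi(\delta)J\le2\int_{\p B_s}\phi(\delta)^{1/2}|\nabla\F|$ for almost every $s<1$. Multiply by $1-s$, integrate, and use (\ref{KJ}). With $\eta(x'):=1-|x'|$ we find
\[
\int_B\eta^2\phi(\delta)J\le4\int_B\eta\,\phi(\delta)^{1/2}|\nabla\F|\le C\Big(\int_B\eta^2\phi(\delta)J\Big)^{1/2}\Big(\int_BK\Big)^{1/2}.
\]
The middle term is therefore bounded independently of $\ep$. The functions $u_\ep:=\log\log(1/(\delta+\ep))$ satisfy $|\nabla u_\ep|\le\phi(\delta)^{1/2}|\nabla\F|$, and they stay bounded on a small disc where $\delta>0$. Hence they are bounded in $W^{1,1}_{loc}(B)$.

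Suppose that $\{\delta=0\}\cap B$ contains a non-trivial continuum. Then, in some square $Q\Subset B$, it meets a family of parallel segments of positive measure. On each of them $\max u_\ep=\log\log(1/\ep)$, which contradicts the bound in $W^{1,1}(Q)$.

If $d(x,x')=0$ with $x'\ne x$, a Hausdorff limit of almost minimizing paths would contain such a continuum. This proves the first assertion. If $\F$ is constant on a continuum, then $d$ vanishes on it, by lemma~\ref{lm-lsc} applied to paths in shrinking neighborhoods and constant curves $\gamma_k$. This proves the second.
\fin

\subsection{Proof of theorem~\ref{th-1}.}

We prove a weighted statement, which will be used again in the next section.

\begin{Prop}\label{prop-eq}
Let $\F$ be target harmonic with weight $\theta$ and satisfy (\ref{hyp}). Then $\F$ is continuous, and it is either constant or light. On every open set where $\theta$ is bounded,
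\be\label{eq}
-\dv(\theta\nabla\F)=\theta\,A(\F)(\nabla\F,\nabla\F)\qquad\mbox{in }{\mathcal D}'.
\ee
\hfill$\Box$
\end{Prop}

\pf{proposition~\ref{prop-eq}}
The alternative follows from lemma~\ref{lm-light} and the connectedness of $\Sigma$. Assume that $\F$ is light and that $\theta$ is bounded on $B$. Then $G$ is dense in $B$. Let $\varphi\in C^\infty_c(B)$. By lemma~\ref{lm-light}, the support of $\varphi$ is at a positive $d$-distance $2R$ from $\p B$. Below, $C$ may depend on $\varphi$ but not on $r$.

Write $B^d_r(x)$ for the balls of $d$. Suppose $d(x,\p B)\ge R$ and $r\le R$. Lemma~\ref{lm-area} with $B'=B$, $z=\pi(x)$ and $\phi={\bf 1}_{[0,r)}$ gives
\be\label{quad}
\int_{B^d_r(x)}J\le Cr^2 .
\ee
It also shows that $\pi(B^d_r(x))\subset c([0,\ell]\times[0,r/R])$. By (\ref{cone}), $B^d_r(x)$ is then covered by at most $C$ balls of radius $r/100$.

Let $r$ be small and let $(x_j)$ be a maximal $r$-separated set for $d$. Put
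\[
\psi_j:=\big(2-d(x_j,\cdot)/r\big)^+,\qquad\varphi_r:=\sum_j\varphi(x_j)\,\psi_j\Big/\sum_j\psi_j .
\]
The function $\varphi_r$ is admissible and vanishes on $\p B$. It also vanishes on $B^d_r(x_j)$ unless $B^d_{3r}(x_j)$ meets the support of $\varphi$. We keep only these indices $j$. By the covering property the balls $V_j:=B^d_{4r}(x_j)$ have bounded overlap, and
\[
|\nabla\varphi_r|\le C\,\frac{o_j}{r}\,|\nabla\F|\quad\mbox{on }B^d_r(x_j),
\]
where $o_j$ is the euclidean diameter of the connected set $B^d_{3r}(x_j)$.

The function $\min(1,(4-d(x_j,\cdot)/r)^+)$ equals $1$ on that set and vanishes near $\p B$. Integrating its gradient along horizontal and vertical lines, and using (\ref{KJ}) and (\ref{quad}), we get
\[
o_j\le\frac Cr\int_{V_j}|\nabla\F|\le\frac Cr\Big(\int_{V_j}J\Big)^{1/2}\Big(\int_{V_j}K\Big)^{1/2}\le C\Big(\int_{V_j}K\Big)^{1/2}.
\]
In particular $\max_jo_j\to0$, so $\varphi_r\to\varphi$ uniformly. Moreover
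\[
\int_B\frac{|\nabla\varphi_r|^2}{K}\le C\sum_j\frac{o_j^2}{r^2}\int_{B^d_r(x_j)}J\le C\sum_j\int_{V_j}K\le C\int_BK .
\]
Since $K\in L^1$, the space $L^2(K^{-1}dx)$ embeds in $L^1$. Hence $\nabla\varphi_r\rightharpoonup\nabla\varphi$ in $L^2(K^{-1}dx)$. By (\ref{hyp}), $\theta\nabla\F$ belongs to the dual space $L^2(K\,dx)$. So for $e\in\R^m$, lemma~\ref{lm-test} gives $\cL(\varphi e)=\lim\cL(\varphi_re)=0$.
\fin

When $\theta\equiv1$, the map $\F$ is thus continuous and weakly harmonic, hence smooth \cite{Hel}. The second assertion of theorem~\ref{th-1} follows from H\"older's inequality. \hfill$\Box$

\section{Real multiplicities.}

Let $\F$ and $\theta$ be as in theorem~\ref{th-3}. Condition (\ref{hyp}) holds, so $\F$ is continuous and light. We set $\theta=1$ where $\nabla\F=0$, and then normalize so that $\mathrm{ess\,inf}\,\theta=1$.

For an open set $U$, let ${\bf v}_U$ be the rectifiable varifold with mass measure $\mu_U:=\F_*(\frac12{\bf 1}_U\theta|\nabla\F|^2dx)$. At almost every $y$ its density is the sum of $\theta$ over the preimages of $y$ in $U$ at which the differential has rank two. Away from $\F(\p U)$ it has bounded generalized mean curvature, normal to $N^n$.

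By lightness, each $x_0$ has arbitrarily small neighborhoods $U$ with $y_0:=\F(x_0)\notin\F(\p U)$. The monotonicity formula \cite[\S17]{Si} gives, for $y$ near $y_0$ and small $s$,
\be\label{mono}
\mu_U(B_s(y))\le Cs^2,\qquad\int_{B_s(y_0)}\frac{|(y'-y_0)^\perp|^2}{|y'-y_0|^4}\,d\mu_U(y')<\infty ,
\ee
where $\perp$ denotes the component normal to the varifold. In particular $\theta$ is locally bounded, and (\ref{eq}) holds on $\Sigma$.

We shall use two known results.
\begin{itemize}
\item {\it Allard's theorem} \cite{All}, \cite[Theorem 24.2]{Si}. There are $\ep_0,\gamma_0\in(0,1)$ with the following property. Suppose that a rectifiable $2$-varifold in $B_s(y)$ has density at least $1$, contains $y$ in its support, has mass less than $(1+\ep_0)\pi s^2$, and has mean curvature at most $\ep_0/s$. Then its support in $B_{\gamma_0s}(y)$ is a $C^{1,3/4}$ graph.
\item {\it The planar conductivity theorem} \cite[Section 6]{PR}. Let $f\in W^{1,2}(D^2,\R^2)$ be non-constant and weakly conformal, with $\dv(\vartheta\nabla f)=0$ for a real function $\vartheta$ bounded above and below by positive constants. Then $f$ is harmonic and $\vartheta$ is constant.
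\end{itemize}
We also need an elementary case of Duggan's constancy theorem \cite{Du}.

\begin{Lm}\label{lm-const}
A rectifiable varifold supported on a connected $C^{1,3/4}$ surface $M$, with bounded mean curvature $H$ normal to $M$, has constant density. \hfill$\Box$
\end{Lm}

\pf{lemma~\ref{lm-const}}
Let $\mu$ be the mass measure and $\chi$ a smooth radial bump function with integral $1$ on planes through the origin. Put $\chi_r(y):=r^{-2}\chi((y-y_1)/r)$ and $m_r(y_1):=\int\chi_r\,d\mu$. For a unit vector $e\in T_{y_1}M$,
\[
\p_em_r(y_1)=-\int\dv_M(\chi_re)\,d\mu-\int e^\perp\cdot(\nabla\chi_r)^\perp\,d\mu=\int\chi_r\,H\cdot e\,d\mu-\int e^\perp\cdot(\nabla\chi_r)^\perp\,d\mu .
\]
On the support of $\chi_r$, which has mass $O(r^2)$, we have $|e^\perp|\le Cr^{3/4}$ and $|(\nabla\chi_r)^\perp|\le Cr^{-4}|(y-y_1)^\perp|\le Cr^{-9/4}$. So $\p_em_r=O(r^{1/2})$ locally uniformly on $M$. Since $m_r$ converges pointwise to the density, the density is constant.
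\fin

\begin{Lm}\label{lm-prop}
Let $1\le c<1+\ep_0$. Assume that $\theta(x_0+r\,\cdot)$ converges to $c$ locally in measure on a half plane as $r\to0$. Then $\theta=c$ almost everywhere near $x_0$. \hfill$\Box$
\end{Lm}

\pf{lemma~\ref{lm-prop}}
We take $x_0=0$ and $y_0=0$. For a neighborhood $U$ of $0$ with $0\notin\F(\p U)$, let $\Theta_U$ be the density of ${\bf v}_U$ at $0$. Let $\Theta$ be the infimum of these numbers, and fix $U$ with $\Theta_U<\Theta+1$.

\medskip\noindent{\it Step 1: doubling.} Put $\omega(r):=\max_{\ov{B_r}}|\F|>0$ and $\lambda:=\log(\omega(2r)/\omega(r))$. If $\lambda\ge1$, consider
\[
\zeta:=\min\big(1,\lambda^{-1}\log^+(|\F|/\omega(r))\big).
\]
Summing (\ref{mono}) over dyadic scales gives $\int_U|\nabla\zeta|^2\le C/\lambda$. The function $\zeta$ vanishes on $B_r$. By lemma~\ref{lm-cont}(b) it takes the value $1$ on every circle $\p B_t$ with $2r\le t\le3r$. The Sobolev inequality on these circles and the Poincar\'e inequality on $B_{3r}$ give $1\le C\int_{B_{3r}}|\nabla\zeta|^2$. Hence $\omega(2r)\le C\omega(r)$ for all small $r$.

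\medskip\noindent{\it Step 2: the blow-up.} Let $x_k\to0$ with $r_k:=|x_k|>0$. Put $\F_k:=\F(r_k\,\cdot)/\omega(r_k)$ and $\theta_k:=\theta(r_k\,\cdot)$. By step 1, (\ref{mono}) and lemma~\ref{lm-cont}(b), the maps $\F_k$ are locally bounded in $W^{1,2}$ and equicontinuous. Along a subsequence they converge locally uniformly to a map $f$ with $f(0)=0$ and $\max_{\ov{B_1}}|f|=1$.

By (\ref{eq}), $\dv(\theta_k\nabla\F_k)\to0$ in $L^1_{loc}$. On a disc, let $\Psi_k$ solve $\dv(\theta_k\nabla\Psi_k)=0$ with the boundary values of $\F_k$. These solutions are uniformly bounded by the maximum principle, so testing with $\F_k-\Psi_k$ shows that $\F_k-\Psi_k\to0$ in $W^{1,2}$.

We can thus apply $G$-compactness and the div-curl lemma \cite{JKO}. Along a subsequence there is a symmetric matrix field $a$ on $\R^2$, with $I\le a\le CI$, such that for all $i,j$
\be\label{G}
\theta_k\nabla\Phi_k^i\rightharpoonup a\nabla f^i,\qquad\dv(a\nabla f^i)=0,\qquad\theta_k\nabla\Phi^i_k\cdot\nabla\Phi^j_k\rightharpoonup a\nabla f^i\cdot\nabla f^j ,
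\ee
the last convergence being in the sense of measures. A solution of $\dv(a\nabla u)=0$ is a harmonic function composed with a quasiconformal homeomorphism \cite[Chapter 16]{AIM}. So it is constant as soon as it is constant on an open set.

\medskip\noindent{\it Step 3: $f$ is planar.} On the half plane we have $a=cI$, and (\ref{G}) shows that $\nabla\F_k\to\nabla f$ in $L^2_{loc}$ there. So on the half plane $f$ is harmonic, conformal and non-constant. The integral in (\ref{mono}) is scale invariant and tends to zero with $s$. By Fatou's lemma, the position vector is tangent to the minimal surface parametrized by $f$.

Differentiating this relation shows that the position vector lies in the kernel of the second fundamental form. This form is trace free, so it vanishes. Thus $f$ maps an open set into a plane $\Pi$ through $0$. By unique continuation $f(\R^2)\subset\Pi$.

By (\ref{G}), the energy of the components of $\F_k$ orthogonal to $\Pi$ tends to zero locally. Since $\F_k$ is conformal, the $\Pi$-block of $\nabla\F_k\nabla\F_k^t$ differs from a multiple of the identity by at most the corresponding energy density. Hence $\nabla f\,a\,\nabla f^t$ is a multiple of the identity of $\Pi$.

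Let $h$ be a quasiconformal homeomorphism of $\R^2$, with $h(0)=0$, giving isothermal coordinates for $a$. Then $f\circ h^{-1}$ is weakly conformal and solves the conductivity equation with coefficient $\sqrt{\det a}\circ h^{-1}$. By the planar conductivity theorem, $\sqrt{\det a}\equiv c$ and $f\circ h^{-1}$ is holomorphic or anti-holomorphic. Moreover
\be\label{mass}
\tfrac12\theta_k|\nabla\F_k|^2\,dx\rightharpoonup c\,|\det\nabla f|\,dx .
\ee

\medskip\noindent{\it Step 4: $f$ is locally injective away from $0$.} By (\ref{mass}), the average number of preimages under $f$ of the points of any disc centered at $0$ is at most $\Theta_U/c$. By Picard's theorem, $f\circ h^{-1}$ is a polynomial in $z$ or $\bar z$ of degree at most $\Theta_U/c$.

Let $l$ be its order at $0$. Take a neighborhood $V$ of $0$ which $f$ maps properly, with degree $l$, onto a disc centered at $0$. For large $k$ the varifold ${\bf v}_{r_kV}$ has density at least $\Theta$ at $0$. The monotonicity formula and (\ref{mass}) then give $c\,l\ge\Theta$. So the degree of the polynomial is less than $l+1$, and it is a monomial.

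\medskip\noindent{\it Step 5: conclusion.} We may assume that $x_k/r_k\to x_*$. Take a small disc $V$ around $x_*$ such that $f$ is injective on $\ov V$, and let $s>0$ be small. Consider the varifold induced by $(\F_k,\theta_k)$ on $V$. The point $y_k:=\F_k(x_k/r_k)$ is in its support, its mean curvature in $B_s(y_k)$ tends to zero, and its mass in this ball tends to $c\pi s^2$.

For large $k$, Allard's theorem and lemma~\ref{lm-const} show that its density is constant near $y_k$. By monotonicity this constant is less than $2$. As $\theta\ge1$, almost every point of the support near $y_k$ has a single preimage of rank two in $V$. Therefore $\theta$ is a.e.\ constant on $\{\nabla\F\ne0\}$ near $x_k$. By (\ref{eq}), $\F$ is harmonic near $x_k$. Being light, it has $\nabla\F\neq0$ a.e.\ there, so $\theta$ is a.e.\ constant near $x_k$.

The sequence $x_k$ was arbitrary. Hence $\theta$ is locally constant on a punctured disc around $0$, and so constant on it. By hypothesis its value is $c$.
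\fin

\pf{theorem~\ref{th-3}}
Choose a Lebesgue point of $\theta$ with value $c<1+\ep_0$. Let $O$ be the largest open set on which $\theta=c$ almost everywhere. It is not empty, by lemma~\ref{lm-prop}. If $O\ne\Sigma$, some coordinate disc contained in $O$ has a boundary point $x_0\notin O$. Lemma~\ref{lm-prop} applies at $x_0$, which is a contradiction. So $\theta$ is constant, and $\F$ is smooth and harmonic by theorem~\ref{th-1}. Being conformal and non-constant, it is a branched minimal immersion.
\fin

\section{The optimality of the exponents.}

In the examples below, the target harmonic identity holds for every smooth domain.

\subsection{A Lipschitz example.}

When $q=\infty$ we have $p<1$. View the domain $S^2$ as the compactified cylinder with coordinates $(t,\alpha)\in\R\times S^1$. Let $h$ solve $h'=(1+\sin^2h)^{1/2}$ with $h(0)=0$, up to the time $t_1$ at which $h=\pi$. Extend $h$ by constants and put
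\[
\F:=(\sin h\cos\alpha,\ \sin h\sin\alpha,\ \cos h)\in S^2 .
\]
This map is Lipschitz and not $C^1$, so it is not harmonic. On $0<t<t_1$ it is harmonic, because $h''=\sin h\cos h$, and $K=h'/\sin h\le C/\min(t,t_1-t)$. Elsewhere $K=1$. So $K\in L^p$ for all $p<1$.

Integrating by parts, $\cL(v)$ reduces to the integrals of $v\cdot\p_t\F$ over the circles $t=0$ and $t=t_1$. On each of them $\p_t\F$ has mean zero and $v={\bf 1}_\Om F(\F)$ is constant. Hence $\F$ is target harmonic.

\subsection{The laminates.}

Assume now $q<\infty$. Increasing $p$ and $q$ if necessary, we may assume $p\ge1$, $q>2$ and $1/p+2/q>1$.

We shall obtain $\F$ as a limit of diffeomorphisms $\F_k$ solving $\dv(a_k\nabla\F_k)=0$ with $a_k>I$. The energy carried by $a_k-I$ will tend to zero, while the flux it carries will not. The constraints are linear in the coordinates of the target, so we use the gradient $G$ of the inverse map and the stress tensor $T$ as variables.

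A {\it state} is a pair $X=(G,T)$ of $2\times2$ matrices, with $\det G>0$ and $T$ symmetric. We associate with it
\[
P:=G^{-1},\qquad a:=\frac{G\,T\,G^t}{\det G},\qquad\cC:=K^p+|P|^q,\qquad\cD:=\tr\big(P(a-I)P^t\big),
\]
where $K$ is the distortion of $P$ and $|P|$ its operator norm. Let $\cU$ be the open set $\{a>I\}$.

A {\it splitting} of $X$ is a convex combination $X=\lambda_1X_1+\lambda_2X_2$ of states with
\[
X_1-X_2=(\xi\otimes n,\ \sigma\,n^\perp\otimes n^\perp),\qquad\xi\in\R^2,\ \sigma\in\R,\ |n|=1 .
\]
Along the segment $[X_1,X_2]$ both $\det G$ and $\cof G$ are affine. The condition $a>I$ reads $Tv\cdot v>|\cof G\,v|^2/\det G$ for all $v\ne0$. So the segment lies in $\cU$ if its end points do. We give $X_i$ the {\it probability} $\lambda_i\det G_i/\det G$. A {\it laminate} of $X$ is the random state obtained from $X$ by finitely many successive splittings in $\cU$, and $\E$ denotes expectation.

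For $\det L>0$ and $R\in SO(2)$, the transformation $(P,a)\mapsto(LPR^t,RaR^t)$ is linear in $(G,T)$. It preserves splittings and their probabilities. We can therefore {\it normalize} any state so that $P=I$ and $a$ is diagonal. If a normalized state leads to a matrix $P'$, the original state leads to $PRP'R^t$. This matrix has distortion at most $K(P)K(P')$ and norm at most $|P||P'|$.

Write $[u_1,u_2;\sigma_1,\sigma_2]$ for the state with $P=\diag(u_1,u_2)$ and $a=\diag(\sigma_1/u_1,\sigma_2/u_2)$. For this state $G=\diag(1/u_1,1/u_2)$ and $T=\diag(\sigma_1/u_2,\sigma_2/u_1)$. It follows that the two moves below are splittings, with the stated probabilities.
\begin{itemize}
\item {\it Move 1.} Keep $(u_2,\sigma_1)$ and replace $(u_1,\sigma_2)$ by a two-valued random pair with the same mean.
\item {\it Move 2.} Keep $(u_1,\sigma_2)$ and replace $(u_2,\sigma_1)$ by a two-valued random pair with the same mean.
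\end{itemize}

The assumption on $p$ and $q$ allows us to choose $\vartheta$ with $1-1/p<\vartheta<2/q$. Put
\[
\mu:=q\vartheta,\qquad\nu:=(p-1)(1-\vartheta)+(q-1)\vartheta,\qquad\mbox{so that }\ 0<\nu<\mu<2 .
\]
Fix $M\ge2$ such that
\be\label{M}
2^\nu\big(M^{\mu-2}+M^{\nu-\mu}\big)\le\tfrac14\qquad\mbox{and}\qquad2^q/M\le\tfrac12 .
\ee
Set $\beta:=4M$ and $\eta:=\frac14(2M)^{-q}$. The constants $S\ge16$ and $\Lambda_0$ will be chosen later. We use two disjoint open subsets of $\cU$, each with a continuous function $\cR$.
\begin{itemize}
\item $\cW$ is the set where the eigenvalues $b<\tau$ of $a$ satisfy $b>\beta$ and $\tau>Sb$. On it
\[
U:=K^p\tau^{p-1},\quad V:=|P|^q\tau^{q-1},\quad W:=U^{1-\vartheta}V^\vartheta=K^{p(1-\vartheta)}|P|^\mu\tau^\nu,\quad\cR:=K^p+W+\eta V .
\]
\item $\cG$ is the set where the eigenvalues of $a-I$ lie in $(0,1)$ and have ratio in $(1/2,2)$. On it $\cR:=\Lambda_0\,\cC\,\tr(a-I)$.
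\end{itemize}
We have $\cD\le C\cR$ on $\cW\cup\cG$. Indeed $|P|^2\le\cC$, and on $\cW$ we have $|P|^2\tau\le1+V$.

\begin{Lm}\label{lm-conv}
Let $X=[1,1;a_1,a_2]\in\cU$, and let $0<t\le\min(1/4,1/a_1)$ satisfy $8\beta S\,t\le\min_i(a_i-1)$. Then $X$ has a laminate with three values. Two of them lie in $\cW$, have probability at most $t$, and satisfy $\tau\le3\,(a_1+\max_i(a_i-1)/t)$. The third has $a=(1+\ep)I$, with $\ep>0$ as small as we wish.

If $a_1\le2$, the first two satisfy $|P|+|P^{-1}|\le C$ and the third satisfies $|P-I|\le Ct$, with $C$ depending only on $\beta$. \hfill$\Box$
\end{Lm}

\pf{lemma~\ref{lm-conv}}
Put
\[
u:=\frac{1-ta_1/(2\beta)}{1-t}\in[\tfrac12,\tfrac43],\qquad s:=\frac1{1-t+t/(2\beta)}\in[1,\tfrac43].
\]
By move 1, split $X$ into $[a_1/(2\beta),1;a_1,\sigma]$, with probability $t$, and $[u,1;a_1,s]$. By move 2, split the latter into $[u,s/(2\beta);\sigma',s]$, with probability $t$, and $[u,s;u,s]$. The mean value conditions give
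\[
\frac{a_2-1}t\le\sigma\le\frac{a_2-1}t+1,\qquad\sigma'=\frac{a_1-1}t+\frac{a_1}{2\beta}.
\]
The three final matrices $a$ are $\diag(2\beta,\sigma)$, $\diag(\sigma'/u,2\beta)$ and $I$. The first two states are in $\cW$. Finally, replace the third by $[u,s/(1+\ep);(1+\ep)u,s]$. For small $\ep$ this changes the second state only slightly, and it stays in $\cW$.
\fin

\begin{Lm}\label{lm-step}
For suitable $S$, $\Lambda_0$ and $C_0$, every $X\in\cW\cup\cG$ has a laminate with values in $\cW\cup\cG$ such that
\[
\E\,\cR\le\tfrac34\,\cR(X),\qquad\E\,\cC\le\cC(X)+C_0\,\cR(X).\eqno\Box
\]
\end{Lm}

\pf{lemma~\ref{lm-step}}
Let first $X\in\cW$, with normalized form $[1,1;\tau,b]$. Note that $\tau>64M$. The quantities $K,P,U,V,W$ refer to the original state $X$.

For $x\in\{M,1/M\}$, move 2 splits a state $[x,1;\tau,b']$ into
\be\label{adjust}
Y=[x,x;x\tau',b'],\ \mbox{ with probability }w:=\tfrac12\min(1,1/x),\qquad\mbox{and}\qquad Z=[x,y;2x,b'] .
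\ee
Here $y=(1-wx)/(1-w)\in[\frac12,2]$ and $\tau'=(\tau-2x(1-w))/(wx)$. Thus $\tau'/\tau\in[\frac32,2]$ if $x=M$, and $\tau'/\tau\in[\frac32M,2M]$ if $x=1/M$. In $Y$ the matrix $P$ is multiplied by the scalar $x$, so $K$ is unchanged.

\medskip\noindent{\it Case 1: $V\le U$.} By move 1, split $X$ into $[M,1;\tau,Mb]$, with probability $1/(M+1)$, and $[1/M,1;\tau,b/M]$. Apply (\ref{adjust}) to both. The two states $Y$ have eigenvalues $b$ and $\tau'$, so they lie in $\cW$. Their probabilities are at most $1/(2M^2)$ and $1/2$. Since $V\le W$ in this case, (\ref{M}) shows that they contribute to $\E\,\cR$ at most
\[
\tfrac58K^p+2^\nu\big(M^{\mu-2}+M^{\nu-\mu}\big)W+\eta\,(2M)^qV\le\tfrac58\,\cR(X).
\]

\medskip\noindent{\it Case 2: $V>U$.} By move 1, split $X$ into
\[
X'=[\tau/(1+\ep),1;\tau,1+\ep]\in\cG\qquad\mbox{and}\qquad[1/M,1;\tau,b'] .
\]
For small $\ep$, the mean value conditions give $X'$ a probability at most $2/\tau$, and $b\le b'\le\frac32b$. So $X'$ contributes to $\E\,\cC$ at most $2(U+V)\le4V$. Apply (\ref{adjust}) to the second state. The state $Y$ has eigenvalues $Mb'$ and $\tau'$, whose ratio is at least $\tau/b$. So it lies in $\cW$. By (\ref{M}) it contributes to $\E\,\cR$ at most $\frac12K^p+\frac14W+\frac12\eta V\le\frac12\cR(X)$.

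\medskip

In both cases each state $Z$ has $a=\diag(2,a_2)$ with $2\le a_2\le2Mb$. We normalize it and apply lemma~\ref{lm-conv} with $t=1/(8\beta S)$. The resulting states in $\cW$ have total probability at most $1/S$. Their largest eigenvalue is at most $CSb\le C\tau$, and their matrices $P$ differ from that of $X$ by factors which are bounded together with their inverses. These bounds do not depend on $S$. So these states contribute at most $C\cR(X)/S$ to $\E\,\cR$, and we fix $S$ so that $C/S\le1/16$.

The states in $\cG$ contribute arbitrarily little to $\E\,\cR$ as $\ep\to0$, whatever $\Lambda_0$ is. This proves the first inequality. All final states other than $X'$ satisfy $\cC\le C\,\cC(X)\le C\cR(X)$, which gives the second.

Let now $X\in\cG$. Apply lemma~\ref{lm-conv} with $t=\min_i(a_i-1)/(8\beta S)$. The two states in $\cW$ have total probability at most $\tr(a-I)$ and satisfy $\tau\le3(2+16\beta S)$. Hence they satisfy $\cR\le C_1\cC(X)$, with $C_1$ independent of $\Lambda_0$. Taking $\Lambda_0=2C_1$ and $\ep$ small gives the first inequality. The second follows from $\E\,\cC\le(1+Ct)\,\cC(X)$.
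\fin

\subsection{Proof of theorem~\ref{th-2}.}

It remains to treat $q<\infty$. For $X\in\cU$ define
\[
\cV(X):=\max\big\{\cC(X),\ \inf\E(\cC+4C_0\cR)\big\},
\]
where the infimum is over the laminates of $X$ with values in $\cW\cup\cG$. This function is finite by lemma~\ref{lm-conv}. It is upper semi-continuous, because laminates can be translated and $\cW\cup\cG$ is open. On $\cW\cup\cG$ we have $\cV\le\cC+4C_0\cR$.

Applying lemma~\ref{lm-step} to all the values of a laminate does not increase $\E(\cC+4C_0\cR)$, and it multiplies $\E\,\cR$ by at most $3/4$. Starting from an almost optimal laminate and iterating, we obtain for each $X\in\cU$ and $\ep>0$ a laminate with
\be\label{red}
\E\,\cV<\cV(X)+\ep,\qquad\E\,\cD<\ep .
\ee

Let $\T^2=\R^2/{\mathbb Z}^2$. A {\it subsolution} is a pair $(\Psi,T)$, where $\Psi$ is a smooth diffeomorphism of $\T^2$ homotopic to the identity, $T$ is a smooth symmetric field with $\dv T=0$, and $(\nabla\Psi,T)\in\cU$ everywhere. For a function $f$ on $\cU$ we write
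\[
I_f(\Psi,T):=\int_{\T^2}f(\nabla\Psi,T)\,\det\nabla\Psi\,dy .
\]
Start from $(\Psi_0,T_0)=(\mathrm{id},2I)$ and apply proposition~\ref{prop-A} repeatedly, with rapidly decreasing $\ep$. We get subsolutions $(\Psi_k,T_k)$ with $I_\cV$ bounded, $I_\cD\to0$ and $\int T_k=2I$. Put $\F_k:=\Psi_k^{-1}$. We may arrange that $\Psi_k$ and $\F_k$ converge uniformly, so that $\F:=\lim\F_k$ is a homeomorphism, and also that
\be\label{fast}
\|\Delta\F_k\|_{L^1}\,\|\F-\F_k\|_{L^\infty}\to0 .
\ee
Since $\cC\le\cV$, the maps $\F_k$ are bounded in $W^{1,q}$ and their distortions are bounded in $L^p$.

Changing variables and using $T=PaP^t/\det P$, we have for every continuous matrix field $Q$ on $\T^2$
\be\label{stress}
\Big|\int Q(\F_k):\nabla\F_k\nabla\F_k^t\,dx-\int Q:T_k\,dy\Big|\le C\,\|Q\|_\infty\,I_\cD(\Psi_k,T_k)\to0 .
\ee
With $Q=I$ this gives $\int|\nabla\F_k|^2\to4$. By (\ref{fast}), $\int\nabla\F_k\cdot\nabla(\F-\F_k)\to0$. Together with weak convergence this gives $\int|\nabla\F|^2=4$, so $\F_k\to\F$ strongly in $W^{1,2}$. The distortion is a lower semi-continuous function of the gradient. By Fatou's lemma, $K\in L^p$ and $\F\in W^{1,q}$.

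Taking $Q=\nabla F$ in (\ref{stress}) and using $\dv T_k=0$, we obtain $\int\nabla\F\cdot\nabla(F(\F))=0$ for every smooth vector field $F$ on $\T^2$. Since $\F$ is a homeomorphism, each test function ${\bf 1}_\Om F(\F)$ equals $({\bf 1}_{\F(\Om)}F)(\F)$ and is of this form. For an isometric embedding $\T^2\subset\R^4$, the normal part of $F$ does not contribute to $\cL$. So $\F$ is target harmonic.

A harmonic map of $\T^2$ homotopic to the identity is a translation, and its energy is $2$. As $\F$ has energy $4$, it is not harmonic. \hfill$\Box$

\appendix
\renewcommand{\thesection}{\Alph{section}}
\section{Appendix}

The following is the usual convex integration step, adapted to our variables.

\begin{Prop}\label{prop-A}
Let $\cV,\cD:\cU\to[0,\infty)$ be upper semi-continuous and satisfy (\ref{red}). For every subsolution $(\Psi,T)$ and every $\ep>0$ there is a subsolution $(\Psi',T')$ with $\|\Psi'-\Psi\|_\infty<\ep$, $\int T'=\int T$, and
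\[
I_\cV(\Psi',T')<I_\cV(\Psi,T)+\ep,\qquad I_\cD(\Psi',T')<\ep .\eqno\Box
\]
\end{Prop}

\pf{proposition~\ref{prop-A}}
We perturb by $(\psi,\cof\nabla^2w)$, with $\psi$ and $w$ smooth and compactly supported in squares. This preserves the symmetry, the divergence and the mean of $T$.

Consider first a constant state $X$ on a square, and one splitting of it. Let $h$ be smooth and $1$-periodic with $-\lambda_1\le h''\le\lambda_2$, where $h''$ equals $\lambda_2$ and $-\lambda_1$ on intervals of lengths close to $\lambda_1$ and $\lambda_2$. Let $0\le\chi\le1$ be a cut-off function equal to $1$ on most of the square. For large $j$ put
\[
\psi:=j^{-1}\chi\,h'(jy\cdot n)\,\xi,\qquad w:=\sigma\,j^{-2}\chi\,h(jy\cdot n).
\]
The field $X+(\nabla\psi,\cof\nabla^2w)$ stays within $O(1/j)$ of the segment $[X_1,X_2]$. It equals $X_i$ on an open set of relative measure close to $\lambda_i$.

We repeat the construction in small squares of these open sets. In this way any laminate of $X$ is realized, up to a set of arbitrarily small measure, by a field with values in a compact subset of $\cU$ which depends only on the laminate. On this compact set $\cV$ and $\cD$ are bounded. By the definition of the probabilities, the mean of $f\det G$ over the square is then as close as we wish to $\det G(X)\,\E f$, for $f=\cV$ and $f=\cD$. By upper semi-continuity, these means increase by an arbitrarily small amount if $X$ is replaced by a field close enough to $X$ uniformly. The perturbation can be rescaled to any square.

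Now let $X(y):=(\nabla\Psi,T)(y)$, let $\delta>0$, and let $y_0$ be a Lebesgue point of $\cV(X(y))$. Use the laminate of $X(y_0)$ given by (\ref{red}). Every small enough square $Q$ centered at $y_0$ then carries a perturbation with $|\psi|<\delta$ for which the new field $X'$ lies in $\cU$ and satisfies
\[
\int_Q\cV(X')\det G'\le\int_Q(\cV(X)+\delta)\det G,\qquad\int_Q\cD(X')\det G'\le\delta\int_Q\det G .
\]
By Vitali's theorem, finitely many disjoint such squares cover $\T^2$ up to a set on which $\int\cD(X)\det G<\delta$. We perturb in each of them. Since $\int\det G=1$, the required estimates follow with $\delta=\ep/3$. Finally, $\Psi'$ has positive Jacobian and is homotopic to the identity. It is thus a covering of degree one, that is, a diffeomorphism.
\fin

\end{document}
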